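# Scalar curvature lower bounds persist under volume-preserving intrinsic flat convergence and under $L^p$ convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov and Bamler proved that lower bounds for scalar curvature pass to $C^0$ limits of metrics. We prove that they pass to volume-preserving intrinsic flat limits, in every dimension and with no spin, topological or noncollapsing assumption. The bound holds pointwise wherever the limit is Riemannian. On an arbitrary singular limit it holds as an explicit integral inequality. We also prove that the bound persists when the metrics and their inverses converge in $L^p$ with $p>n-1$.

## 1. Introduction

Gromov [G1] proved that the inequality $R\ge\kappa$ for scalar curvature is preserved under $C^0$ convergence of $C^2$ metrics to a $C^2$ metric. Bamler [Ba] gave a proof by Ricci flow. Sequences with $R\ge\kappa$ can develop thin wells, tunnels and changes of topology, so a compactness theory needs much weaker convergence. Gromov and Sormani proposed the intrinsic flat convergence of Sormani and Wenger [SW]. They asked whether the curvature bound survives, and what it should mean on a singular limit [G2, §6.8], [S1], [S2].

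### Previous results

The bound is not preserved by intrinsic flat convergence alone (Krandel–Sweeney [KS]), by uniform convergence of distances (Lee–Topping [LT]), or by convergence in measure alone (Mazurowski–Yao [MY3]). The strongest positive results I know are the following.

* In dimension three, the bound is preserved if there are surjective $(1+o(1))$-Lipschitz maps $M_i\to M$ and the volumes converge [MY2].
* In dimension three, $R\ge0$ is preserved under convergence in measure of uniformly bi-Lipschitz metrics. It is also preserved under $L^p$ convergence of $g_i$ and $g_i^{-1}$, for some large $p$, if Perelman's entropy is almost Euclidean [MY3].
* In all dimensions, convergence in measure suffices if the bi-Lipschitz constants are close to $1$ (Lee [L], following [MY1]).

### New results

We write $M_i\xrightarrow{\mathcal{VF}}X$ if $M_i$ converges to the integral current space $(X,d,T)$ in the intrinsic flat sense and $\operatorname{vol}(M_i)$ converges to the mass of $T$.

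**Theorem 1.** *Let $n\ge2$ and $\kappa\in\mathbb R$. Let $M_i$ be closed connected oriented Riemannian $n$-manifolds with $M_i\xrightarrow{\mathcal{VF}}X$. Suppose that $R_{M_i}\ge\kappa$, or only that*
$$\int_{M_i}(\kappa-R_{M_i})_+^{n/2}\to0. \tag{1}$$
*Then $R\ge\kappa$ on every open subset of $X$ that is locally isometric to an $n$-manifold with a $C^2$ Riemannian metric.*

By [KS], volume convergence cannot be dropped. Gromov conjectured that $R\ge0$ passes from $M_i$ to $M$ if they are joined by thin Riemannian cobordisms, of volume tending to zero, into which they embed preserving distances. He noted that volume convergence might have to be assumed ([G2, §6.8]; see the $(\alpha,\beta)$-convergence conjecture in [MY2]). Such cobordisms give intrinsic flat convergence, so Theorem 1 proves this form of the conjecture in all dimensions.

**Theorem 2.** *Let $g_i,g$ be $C^2$ metrics on an $n$-manifold $M$, $n\ge2$, and let $\kappa:M\to\mathbb R$ be continuous. Suppose that $g_i\to g$ locally in measure, and that $g_i$ and $g_i^{-1}$ are bounded in $L^p_{\rm loc}$ for some $p>n-1$. If $\int_K(\kappa-R_{g_i})_+^{n/2}\,d\mathrm{vol}_{g_i}\to0$ for every compact $K$, then $R_g\ge\kappa$.*

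This contains the Gromov–Bamler theorem. In all dimensions it answers Gromov's question on convergence in measure of uniformly bi-Lipschitz metrics [G2, §3.1.3]. For $p>n-1$ it answers the question in [MY3] of whether the entropy hypothesis can be removed. I do not know whether the exponent $n-1$ is optimal.

Our third result treats arbitrary limits. Write $|A|$ for the operator norm of a linear map and $|A|_1$ for the sum of its singular values. For a nonempty compact set $Q\subset\mathbb R^n$, write $|Q|$ for its measure and $d_Q$ for the distance to it.

**Theorem 3.** *Under the hypotheses of Theorem 1, $X$ carries a canonical measurable Riemannian metric (Lemma 8) with the following property. Let $\Phi=(P,\chi):X\to\mathbb R^n\times\mathbb R$ be bounded and Lipschitz with $\inf|\Phi|>0$, and put $F=P/\chi^{n+2}$ on $\{\chi>0\}$. Let $\alpha$ be a finite sum of forms $h_0\,dh_1\wedge\dots\wedge dh_{n-1}$ with the $h_j$ bounded and Lipschitz. Then for every $Q$,*
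$$|\deg\Phi|\,|Q|\le\int_{\{\chi>0\}}\left(\frac{2|dF|_1-d_Q(F)^2+|\alpha|^2-2*d\alpha-\kappa}{2n}\right)_+^n d\|T\|. \tag{2}$$
*Here $\deg\Phi=T(\Phi^*\omega)$, where $\omega$ is the normalized solid angle form on $\mathbb R^{n+1}\setminus\{0\}$.*

*On a closed connected oriented Riemannian manifold, the family of inequalities (2) is equivalent to $R\ge\kappa$.*

Thus (2) is a generalized scalar curvature bound of the kind sought in [S1, S2]. It involves no derivative of the metric, agrees with the classical bound on manifolds, and holds on every $\mathcal{VF}$ limit. We do not address when a $\mathcal{VF}$-convergent subsequence exists.

### Method and credit

The difficulty is that $M_i$ is uncontrolled on a set of small volume, which may be almost dense. We use an obstruction to positive scalar curvature in integral form (§2), show that small sets contribute nothing to it (§3), and show that it detects the exact value of $R$ at a point (§4).

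The proof in §2 is a Schoen–Yau descent [SY] with Gromov's $\mu$-bubbles [G2]. For shielding and descent past singularities see [LUY], [BHHSZ], [BW], [BZ], and for the trace norm in such arguments see [WWXZ]. The closest precedent is the degree estimate for maps to cubes in [O, §5]. That estimate already uses ordered families of bubbles and their normal speed, and it moves the map off the target near singularities with the help of distance potentials. I claim no novelty for this scheme. We need a particular form with exact constants, so we prove it in full.

## 2. An integral inequality

For a vector field $Y$ put
$$E(Y)=|Y|^2-2\operatorname{div}Y.$$
Call a smooth map $F:U\to\mathbb R^n$ *tame* if it is proper and $|dF|/|F|^2\to0$ as $|F|\to\infty$.

**Theorem 4.** *Let $N$ be a smooth oriented Riemannian $n$-manifold without boundary, not necessarily complete or connected, with $n\ge1$. Let $U\Subset N$ be open, let $F:U\to\mathbb R^n$ be tame, and let $Y$ be a smooth vector field on $N$. Then for every $Q$,*
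$$|\deg F|\,|Q|\le\int_U\left(\frac{2|dF|_1-d_Q(F)^2+E(Y)-R}{2n}\right)_+^n .$$

**Proof.** We first reduce to gradient fields. For compactly supported $u$,
$$\int 4|\nabla u|^2+E(Y)u^2=\int|2\nabla u+uY|^2\ge0 .$$
Take a compact smooth domain containing $\overline U$ in its interior. On each component, the first Dirichlet eigenfunction $u>0$ of $-4\Delta+E(Y)$ satisfies
$$E(-2\nabla\log u)=4\Delta u/u\le E(Y). \tag{3}$$
After shrinking $N$ we may therefore assume $Y=\nabla\psi$. Put
$$S_\psi=R+2\Delta\psi-|\nabla\psi|^2,\qquad \Delta_\psi=\Delta-\nabla\psi\cdot\nabla,\qquad \mathcal D=2|dF|_1-d_Q(F)^2-S_\psi .$$
We prove $|\deg F||Q|\le\int_U(\mathcal D_+/2n)^n$ by induction on $n$.

Let $n=1$. At least $|\deg F|$ components of $U$ are intervals on which $F$ runs from $-\infty$ to $+\infty$ in a suitable arclength parameter. On such an interval, $f=F-\psi'$ takes each value $y\in Q$ at a point where $f'\ge0$. At that point
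$$2f'=2F'-(F-y)^2-S_\psi\le\mathcal D .$$
The area formula gives the claim.

Now let $n\ge2$. Put $k=n-1$, write $F=(F_1,F')$, and let $Q_t=\{y\in\mathbb R^k:(t,y)\in Q\}$. Fix $\varepsilon\in(0,1)$ and put $G=((\mathcal D+\varepsilon)_+/2n)^n$. This function is continuous and has compact support in $U$.

Let $\delta=1/(100n)$. By tameness and compactness of $\overline U$, we can choose $L\ge1$ so large that
$$Q\subset B_{\delta L},\qquad |S_\psi|+1\le\delta L^2\ \text{ on }U,\qquad |dF|_1\le\delta L^2\ \text{ on }\{|F|\le10L\}. \tag{4}$$
We also require that $4n/L$ is less than the injectivity radius at each $x\in\overline U$, and that $\Delta_\psi d(x,\cdot)^2\le4n$ on $B(x,4n/L)$.

*Step 1: an ordered family of bubbles.* Choose a smooth open set $W$ with $\{|F|\le10L\}\subset W\Subset U$. For $|t|<L$, let $\Omega_t\subset W$ minimize
$$\mathcal A_t(\Omega)=\int_{W\cap\partial^*\Omega}e^{-\psi}+\int_\Omega(F_1-t)e^{-\psi}$$
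among sets of finite perimeter. For $s>t$, compare $\Omega_t$ with $\Omega_t\cap\Omega_s$ and $\Omega_s$ with $\Omega_t\cup\Omega_s$. Submodularity of perimeter gives $(s-t)\int_{\Omega_t\setminus\Omega_s}e^{-\psi}\le0$. Hence $\Omega_t\subset\Omega_s$ up to a null set.

We use the standard interior regularity theory for almost minimizing boundaries [Ta], [Ma, Part III], [Mo]. The boundary $\partial\Omega_t\cap W$ is smooth outside a closed set of Hausdorff dimension at most $k-7$, which is empty if $k<7$. With outer normal $\nu$, it satisfies
$$H-\partial_\nu\psi+F_1=t. \tag{5}$$
If $s\to t$ and $\Omega_s\to\Omega_t$ in $L^1$, then near each regular point of $\partial\Omega_t$ the boundaries converge smoothly as single graphs.

Suppose $|F(x)|\le9L$ and $F_1(x)\ge4L$. By (4) and properness, $B(x,4n/L)$ lies in $\{|F|\le10L\}$, and $F_1-t\ge2L$ there. For almost every $\rho\in(2n/L,4n/L)$, with $B=B(x,\rho)$,
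$$2L\int_{\Omega_t\cap B}e^{-\psi}\le\int_{\Omega_t\cap\partial B}e^{-\psi}-\int_{B\cap\partial^*\Omega_t}e^{-\psi}\le\frac{2n}{\rho}\int_{\Omega_t\cap B}e^{-\psi}.$$
The first inequality is comparison with $\Omega_t\setminus B$. The second is the divergence theorem for $\nabla d(x,\cdot)^2/2\rho$. Since $2n/\rho<L$, the set $\Omega_t\cap B$ is null. In the same way, $\Omega_t$ contains a neighbourhood of each $x$ with $|F(x)|\le9L$ and $F_1(x)\le-4L$.

Put
$$\Sigma=\partial\Omega_t\cap\{|F_1|<5L,\ |F'|<4L\},$$
and let $\Sigma^\circ$ be its regular part. We have shown that $|F_1|<4L$ on $\Sigma$, so $F':\Sigma\to B^k_{4L}$ is proper. The image of the singular set is relatively closed and null. Choose a regular value $y_0$ of $F'|_{\Sigma^\circ}$ outside this image, with $|y_0|<\delta L$.

The signed number of preimages of $y_0$ in $\Sigma$ is $\deg F$. To see this, take a $k$-form $\beta$ of integral one supported near $y_0$, and $\eta\in C_c^\infty(-5L,5L)$ equal to $1$ on $[-4L,4L]$. The Gauss–Green theorem gives
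$$\int_{\Sigma^\circ}F'^*\beta=\int_{\Omega_t}F^*(d\eta\wedge\beta)=\int_{\{F_1<0\}}F^*(d\eta\wedge\beta)=\deg F.$$

*Step 2: the speed.* The functions $\operatorname{vol}(\Omega_t)$ and $V(t)=\int_{\Omega_t}G$ are nondecreasing. Fix $t$ at which both are differentiable and $Q_t\neq\emptyset$. It suffices to prove
$$|\deg F|\,|Q_t|\le V'(t), \tag{6}$$
since we can then integrate in $t$ and let $\varepsilon\to0$.

As $s\downarrow t$, the boundaries $\partial\Omega_s$ contain normal graphs of functions $\zeta_s\ge0$ over any given compact part of $\Sigma^\circ$, and $\zeta_s\to0$ smoothly. The quotients $\zeta_s/(s-t)$ are locally bounded in $L^1$, because $\operatorname{vol}(\Omega_s)$ is differentiable at $t$. By (5) they solve linear elliptic equations with right side $1$, whose coefficients converge smoothly to those of the linearization of (5). Interior estimates give a smooth subsequential limit $\phi\ge0$ on $\Sigma^\circ$ with
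$$-\Delta^\Sigma_\psi\phi-\big(|\mathrm{II}|^2+(\operatorname{Ric}+\nabla^2\psi)(\nu,\nu)-\partial_\nu F_1\big)\phi=1. \tag{7}$$
At a zero of $\phi$ the left side would be nonpositive, so $\phi>0$. The region under the graph of $\zeta_s$ lies in $\Omega_s\setminus\Omega_t$. Exhausting $\Sigma^\circ$ by compact sets therefore gives
$$\int_{\Sigma^\circ}G\phi\le V'(t). \tag{8}$$

The Gauss equation and (5) give
$$S_\psi=S^\Sigma_\psi+2(\operatorname{Ric}+\nabla^2\psi)(\nu,\nu)+|\mathrm{II}|^2-(F_1-t)^2 .$$
For a smooth $v>0$ on $\Sigma^\circ$, put $\tilde\psi=\psi-\log\phi-\frac12\log v$. From now on gradients are taken along $\Sigma^\circ$. Direct computation gives
$$S^\Sigma_{\tilde\psi}=S^\Sigma_\psi-\frac{2\Delta^\Sigma_\psi\phi}{\phi}-\frac{\Delta^\Sigma_\psi v}{v}+\big|\nabla\log\phi-\tfrac12\nabla\log v\big|^2+\tfrac12|\nabla\log v|^2 .$$
Together with (7), these identities yield
$$S^\Sigma_{\tilde\psi}\ge S_\psi+(F_1-t)^2-2\partial_\nu F_1+\frac2\phi-\frac{\Delta^\Sigma_\psi v}{v}+\tfrac12|\nabla\log v|^2. \tag{9}$$

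*Step 3: the singular set.* Put $f=F'-y_0$, and let $K$ be the compact set of singular points of $\Sigma$ with $|f|\le3L$. Choose $c,r_0\in(0,1)$ so that $|f|\ge c$ on the $r_0$-neighbourhood of $K$, with $r_0$ less than the injectivity radius of $N$ on $K$.

We claim that for every $\Lambda>0$ there are smooth functions $v\ge1$ on $\Sigma^\circ$ and $\chi_1:N\to[0,1]$, with $\chi_1=0$ near $K$, such that on $\Sigma^\circ$:

* (a) $-\Delta^\Sigma_\psi v\ge\Lambda(v-1)-\varepsilon$;
* (b) $|f|\ge c$ where $v\ge2$;
* (c) $\chi_1=1$ where $v<2$, and $|\nabla\chi_1|\le c\,v^{1/3}/80$.

If $K$ is empty, take $v=\chi_1=1$. Otherwise $k\ge7$ and $\mathcal H^{k-6}(K)=0$. For $x\in K$ let $r=d_N(x,\cdot)$. The mean curvature of $\Sigma^\circ$ is bounded, so $\Delta^\Sigma_\psi r^2=2k+O(r)$, uniformly in $x$. Since $|\nabla r|\le1$,
$$-\Delta^\Sigma_\psi r^{3-k}\ge(k-3)\,r^{1-k}(1-O(r)).$$
Let $\Gamma_x\ge0$ be $r^{3-k}$ times a fixed cutoff function of $r$, supported in $r<r_0$ and equal to $1$ for $r\le r_0/2$. Then $-\Delta^\Sigma_\psi\Gamma_x\ge\Lambda\Gamma_x-C_\Lambda$, with $C_\Lambda$ independent of $x$.

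Given $A>0$, cover $K$ by finitely many balls $B(x_j,r_j)$ with $x_j\in K$, $r_j<r_0/8$ and $AC_\Lambda\sum r_j^{k-6}\le\varepsilon$. Then
$$v=1+A\sum_j r_j^{k-6}\,\Gamma_{x_j}$$
satisfies (a) and (b). Moreover $v\ge4^{3-k}Ar_j^{-3}$ on $B(x_j,4r_j)$.

Obtain $\chi_1$ by mollifying $\min_j\min\{1,(d(x_j,\cdot)/r_j-2)_+\}$ at a scale much smaller than $\min r_j$. It vanishes on $\bigcup B(x_j,r_j)$ and equals $1$ outside $\bigcup B(x_j,4r_j)$. At a point $x$ of the latter union,
$$|d\chi_1|\le2\max\{r_j^{-1}:x\in B(x_j,4r_j)\}.$$
So (c) holds if $A$ is large in terms of $c$ and $k$. This proves the claim.

*Step 4: descent.* Choose a smooth $\lambda:[1,\infty)\to[1,\infty)$ with
$$\lambda=1\text{ on }[1,2],\qquad 0\le s\lambda'(s)\le\lambda(s)/3,\qquad \lambda(s)\ge s^{1/3}/2 .$$
Let $\chi_2$ be a cutoff function of $|f|$, equal to $1$ for $|f|\le2L$ and to $0$ for $|f|\ge3L$, with $|\nabla\chi_2|\le2|df|/L$. Put $\chi=\chi_1\chi_2$. By (4), (b) and (c),
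$$|\nabla\chi|\le\lambda(v)|f|/20. \tag{10}$$
Define
$$\tilde U=\Sigma\cap\{\chi>0\}\Subset\Sigma^\circ,\qquad \tilde F=y_0+\frac{\lambda(v)}{\chi}f,\qquad w=|\tilde F-y_0| .$$
On $\partial\tilde U$ we have $\chi=0$, $d\chi=0$ and $f\ne0$. Hence $\tilde F$ is tame. The preimages of $y_0$ are the zeros of $f$ on $\Sigma$, and $\tilde F=F'$ near them. So $\deg\tilde F=\deg F$ by Step 1.

Put $\tilde{\mathcal D}=2|d\tilde F|_1-d_{Q_t}(\tilde F)^2-S^\Sigma_{\tilde\psi}$. On the open set $\{v<2,\ |f|<2L\}$ we have $\tilde F=F'$. We also have
$$\partial_\nu F_1+\big|dF'|_{T\Sigma}\big|_1\le|dF|_1,\qquad d_Q(F)^2\le(F_1-t)^2+d_{Q_t}(F')^2 .$$
The first inequality follows from $|A|_1=\max_O\operatorname{tr}(O^{T}A)$, the maximum being over isometries, by taking $O$ block diagonal. On this open set, (9) and (a) therefore give
$$\tilde{\mathcal D}+2/\phi\le\mathcal D+\varepsilon. \tag{11}$$

On the rest of $\tilde U$ we have $f\neq0$. Put $a=|df|_1/|f|$. By (10),
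$$2|d\tilde F|_1\le2aw+\tfrac23w|\nabla\log v|+\tfrac1{10}w^2\le2aw+\tfrac13w^2+\tfrac12|\nabla\log v|^2 .$$
Also $d_{Q_t}(\tilde F)^2\ge\frac12w^2-4\delta^2L^2$. Using (4), (9) and (a), we get
$$\tilde{\mathcal D}\le2aw-\tfrac16w^2+4\delta L^2-\Lambda(1-1/v).$$
If $|f|\ge2L$, then $w\ge2L$ and $a\le\delta w/4$, so the right side is negative. If $v\ge2$, the right side is at most $6(\delta L^2/c)^2+4\delta L^2-\Lambda/2$. Since $c$ was fixed before $\Lambda$, we can choose $\Lambda$ to make this negative too.

Thus (11) holds wherever $\tilde{\mathcal D}>0$. Apply the arithmetic–geometric mean inequality to $k$ copies of $\tilde{\mathcal D}/2k$ and one copy of $1/\phi$. It gives
$$(\tilde{\mathcal D}_+/2k)^k\le G\phi\quad\text{on }\tilde U .$$
The induction hypothesis for $(\Sigma^\circ,\tilde U,\tilde F,\tilde\psi,Q_t)$, together with (8), proves (6). ∎

## 3. Discarding sets of small volume

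From now on $n\ge2$. Fix an integer $m\ge2$ and put $q_m=nm/(m-1)$. For a nowhere vanishing map $\Phi=(P,\chi)$ into $\mathbb R^n\times\mathbb R$, let $F_\Phi=P/\chi^m$ on $\{\chi>0\}$. If $c\le|\Phi|\le1/c$, then
$$|dF_\Phi|_1\le C\,|d\Phi|\,(1+|F_\Phi|)^{1+1/m}, \tag{12}$$
with $C=C(n,m,c)$. Indeed, either $\chi\ge c/2$, or $|P|\ge c/2$ and so $\chi^{-m}\le2|F_\Phi|/c$. In particular $F_\Phi$ is tame when $\Phi$ is smooth and $\{\chi>0\}$ is precompact.

Define
$$G_Q(\Phi,d\Phi,e)=\left(\frac{2|dF_\Phi|_1-d_Q(F_\Phi)^2+e}{2n}\right)_+^n$$
where $\chi>0$, and $G_Q=0$ where $\chi\le0$. By (12), this is a continuous function of the variables $\Phi\neq0$, $d\Phi$ and $e\in\mathbb R$.

**Proposition 5.** *Let $D_i$ be compact oriented Riemannian $n$-manifolds of bounded volume, possibly with boundary. Let $\Phi_i=(P_i,\chi_i)$ be smooth, with $c\le|\Phi_i|\le1/c$ and $\chi_i<0$ on $\partial D_i$. Let $Y_i$ be smooth vector fields and $e_i$ uniformly bounded continuous functions. Suppose that for some constant $L$,*
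$$\int_{D_i}(|d\Phi_i|-L)_+^{q_m}+\big(E(Y_i)-R_{D_i}-e_i\big)_+^{n/2}\to0 .$$
*Let $B_i\subset D_i$ be measurable sets with $\operatorname{vol}(B_i)\to0$, outside which $|d\Phi_i|$ is uniformly bounded. Then*
$$|\deg F_{\Phi_i}|\,|Q|\le\int_{D_i\setminus B_i}G_Q(\Phi_i,d\Phi_i,e_i)+o(1).$$

**Proof.** We enlarge the metric conformally to make the integrand of Theorem 4 bounded. Drop the index $i$, and put $s=2q_m/n>2$. By (12) and Young's inequality, there is a constant $C_1$ such that for all $\theta\in(0,1]$,
$$2\theta|dF_\Phi|_1-d_Q(F_\Phi)^2\le C+C(\theta|d\Phi|)^s\le C_1+C_1\theta^2(|d\Phi|-L)_+^s. \tag{13}$$
Choose smooth functions $b>0$ with $\|b\|_{n/2}\to0$ and
$$b\ge C_1(|d\Phi|-L)_+^s+(E(Y)-R-e)_+ .$$
Solve
$$-2\Delta\varphi-(n-2)|\nabla\varphi|^2=b+1-e^{2\varphi} \tag{14}$$
with Neumann boundary condition. This equation is semilinear in $\varphi$ if $n=2$, and in $e^{(n-2)\varphi/2}$ if $n\geq3$. The constants $\frac12\log(1+\min b)$ and $\frac12\log(1+\max b)$ are ordered sub- and supersolutions. So there is a smooth solution $\varphi>0$.

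Put $\xi=e^{2\varphi}-1$. The left side of (14) equals $-2e^{-(n-2)\varphi/2}\operatorname{div}(e^{(n-2)\varphi/2}\nabla\varphi)$. Its integral against $\xi^{(n-2)/2}$ is nonnegative, because $(e^{-\varphi}\xi)^{(n-2)/2}$ is nondecreasing in $\varphi$. Hence $\int\xi^{n/2}\le\int b\,\xi^{n/2-1}$, and so $\|\xi\|_{n/2}\le\|b\|_{n/2}$. With $\theta=e^{-\varphi}$, it follows that
$$\int_D|\theta^{-n}-1|\to0. \tag{15}$$

Put $\tilde g=\theta^{-2}g$ and $\tilde Y=\theta^2(Y+(n-2)\nabla\varphi)$. The conformal change formulas and (14) give
$$\begin{aligned}E_{\tilde g}(\tilde Y)-R_{\tilde g}&=\theta^2\big(E(Y)-R+2\Delta\varphi+(n-2)|\nabla\varphi|^2\big)\\&\le\theta^2e+1-\theta^2-C_1\theta^2(|d\Phi|-L)_+^s .\end{aligned}$$
Apply Theorem 4 to $(\tilde g,F_\Phi,\tilde Y)$. By (13), its integrand is bounded independently of $i$. It is also at most $G_Q(\Phi,\theta\,d\Phi,\theta^2e+1-\theta^2)$.

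By (15), replacing $d\mathrm{vol}_{\tilde g}$ by $d\mathrm{vol}_g$ costs $o(1)$, and $\theta\to1$ uniformly outside sets of volume $o(1)$. Discarding those sets and $B_i$ also costs $o(1)$. On what remains, the arguments of $G_Q$ lie in a fixed compact set, and uniform continuity finishes the proof. ∎

## 4. Detecting the scalar curvature at a point

**Lemma 6.** *Let $g$ be a $C^2$ metric near $p$ with $R(p)<\kappa_0$, and let $m\ge2$. On an arbitrarily small closed coordinate ball $B$ about $p$ there are*

* *a smooth map $\Phi=(P,\chi):B\to\mathbb R^{n+1}\setminus\{0\}$, equal to $(0,-1)$ near $\partial B$, with $|\deg F_\Phi|=1$, and*
* *a smooth vector field $Y$ vanishing near $\partial B$,*

*such that, for some $\gamma>0$ and some closed ball $Q$ of positive radius,*
$$G_Q\big(\Phi,d\Phi,E(Y)-\kappa_0+\gamma\big)\equiv0 .$$

**Proof.** Use normal coordinates $x$ of a smooth metric with the same 2-jet as $g$ at $p$. Write $x$ also for the radial vector field, and $\operatorname{Ric}$ for the constant matrix $\operatorname{Ric}_p$. The usual expansion of the metric gives
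$$|dx|_1=n+\tfrac16\operatorname{Ric}(x,x)+o(|x|^2),\qquad \operatorname{div}x=n-\tfrac13\operatorname{Ric}(x,x)+o(|x|^2),$$
and $g(x,x)=|x|^2+o(|x|^4)$. For $\delta,\lambda>0$ put
$$P=\lambda(1+\delta|x|^2)\,x,\qquad Y=\lambda x-\tfrac12\operatorname{Ric}x,\qquad s=\lambda|x|^2 .$$
Given $\delta$, for all small $r$ the following inequalities hold on $\{|x|\le r\}$ for every $\lambda$, with $C=C(n)$:
$$\begin{aligned}
2|dP|_1&\le2n\lambda+\tfrac13\lambda\operatorname{Ric}(x,x)+C\delta s,\\
-2\operatorname{div}Y&\le-2n\lambda+\tfrac23\lambda\operatorname{Ric}(x,x)+R(p)+\delta(1+s),\\
|Y|^2-|P|^2&\le-\lambda\operatorname{Ric}(x,x)+\delta(1+s)-\delta s^2 .
\end{aligned}$$
The Ricci terms cancel in the sum, so
$$2|dP|_1-|P|^2+E(Y)\le R(p)+\delta\big(2+(C+2)s-s^2\big)\le R(p)+C'(n)\,\delta .$$
Fix $\delta$ so that the right side is less than $\kappa_0$, and then fix $r$.

Choose a smooth radial $\chi\le1$ that equals $1$ for $|x|\le r/2$, is positive exactly for $|x|<r$, and equals $-1$ for $|x|\ge2r$. Cut off $P$ and $Y$ in $2r<|x|<3r$, and let $B=\{|x|\le4r\}$. The map $F=F_\Phi$ has a single zero, which is nondegenerate.

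On $r/2\le|x|<r$, for large $\lambda$,
$$|F|^2-|Y|^2\ge\chi^{-2m}(|P|^2-|Y|^2)\ge c\lambda^2\chi^{-2m},\qquad |dF|_1+|\operatorname{div}Y|\le C\lambda\chi^{-m-1},$$
with $c,C>0$ independent of $\lambda$. For a large fixed $\lambda$, the function $2|dF|_1-|F|^2+E(Y)-\kappa_0$ is therefore negative on all of $\{\chi>0\}$. By (12) it is asymptotic to $-|F|^2$ at the boundary. So it remains negative after adding $\gamma+2\gamma|F|$, for small $\gamma>0$. Take $Q=\overline B_\gamma(0)$, for which $d_Q(F)^2\ge|F|^2-2\gamma|F|$. ∎

## 5. Proof of Theorem 2

We prove a version in which the manifold may vary. Write $\operatorname{dist}(df,SO)$ for the distance from $df$ to the orientation-preserving linear isometries.

**Theorem 7.** *Let $M$ be a connected oriented $n$-manifold with a $C^2$ metric, let $\kappa:M\to\mathbb R$ be continuous, and let $q>n$. Let $f_i:N_i\to M$ be smooth proper maps of nonzero degree from smooth oriented Riemannian $n$-manifolds. All manifolds are without boundary. Suppose that for every compact $K\subset M$ the volumes of $f_i^{-1}(K)$ are bounded and*
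$$\int_{f_i^{-1}(K)}\operatorname{dist}(df_i,SO)^q+\big(|\Lambda^{n-1}df_i|-1\big)_+^2+(\kappa\circ f_i-R_{N_i})_+^{n/2}\to0 .$$
*Then $R_M\ge\kappa$.*

**Proof.** Suppose $R(p)<\kappa_0<\kappa(p)$. Choose $m$ with $q_m\le q$. Take $B,\Phi,Y,Q,\gamma$ from Lemma 6, with $\kappa\ge\kappa_0$ on $B$. After shrinking $B$ slightly, Sard's theorem makes every $D_i=f_i^{-1}(B)$ a compact smooth domain.

Apply (3) on a slightly larger ball and approximate the eigenfunction in $C^2$. This gives a smooth $u>0$ on $B$ with $4\Delta u/u\le E(Y)+\gamma$. Choose $\sigma>0$ with $h=\sigma u-\Delta u>0$, and solve
$$\sigma u_i-\Delta u_i=h\circ f_i\ \text{ in }D_i,\qquad u_i=u\circ f_i\ \text{ on }\partial D_i .$$
By the maximum principle, the $u_i$ lie between fixed positive constants.

Put $z_i=u_i-u\circ f_i$, and define $X_i$ by $\iota_{X_i}\mathrm{vol}=f_i^*(\iota_{\nabla u}\mathrm{vol})$. Then $\operatorname{div}X_i=(\det df_i)\,(\Delta u)\circ f_i$. Integration by parts gives
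$$\int_{D_i}|\nabla z_i|^2+\sigma z_i^2=\int_{D_i}\big\langle X_i-\nabla(u\circ f_i),\nabla z_i\big\rangle+(\det df_i-1)\,\big((\Delta u)\circ f_i\big)\,z_i .$$
Where $\operatorname{dist}(df_i,SO)\le1$, the field $X_i-\nabla(u\circ f_i)$ is bounded by $C\operatorname{dist}(df_i,SO)$. Elsewhere it is bounded by $C(|df_i|+|\Lambda^{n-1}df_i|)$. So it tends to zero in $L^2$. Also $\det df_i-1\to0$ in $L^1$, and $z_i$ is uniformly bounded. Hence $z_i\to0$ in $L^2$, and therefore in $L^{n/2}$.

Put $Y_i=-2\nabla\log u_i$. Then
$$E(Y_i)=4\sigma-4(h\circ f_i)/u_i\le(E(Y)+\gamma)\circ f_i+C|z_i| .$$
Approximating $u_i$ in $C^2$, we may take $Y_i$ smooth at the cost of a uniform error $o(1)$.

Apply Proposition 5 with
$$\Phi_i=\Phi\circ f_i,\qquad e_i=(E(Y)-\kappa_0+\gamma)\circ f_i,\qquad B_i=\{\operatorname{dist}(df_i,SO)>\varepsilon_i\},$$
where $\varepsilon_i\to0$ so slowly that $\operatorname{vol}(B_i)\to0$. By Lemma 6 and continuity, $G_Q(\Phi_i,d\Phi_i,e_i)\to0$ uniformly outside $B_i$. But $|\deg F_{\Phi_i}|=|\deg f_i|\ge1$ and $|Q|>0$. This is a contradiction. ∎

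**Proof of Theorem 2.** The statement is local, so we may assume that $M$ is a ball. By $C^2$ approximation we may assume that each $g_i$ is smooth. Let $f_i$ be the identity $(M,g_i)\to(M,g)$. Let $a_1\le\dots\le a_n$ be the eigenvalues of $g_i$ relative to $g$, and put $\Theta_i=\max(a_n,1/a_1)$. The relative volume density $\rho_i=\prod a_j^{1/2}$ satisfies
$$\rho_i\le\Theta_i^{n/2},\qquad|\Lambda^{n-1}df_i|^2\rho_i\le\Theta_i^{n/2},\qquad|df_i|^q\rho_i\le\Theta_i^{(q+n-2)/2}.$$
Choose $q>n$ with $(q+n-2)/2<p$. All three quantities are then locally uniformly integrable. Convergence in measure now gives the hypotheses of Theorem 7. ∎

Theorem 7 also extends the main theorem of [MY2] to closed connected oriented manifolds of every dimension. Let $f_i:N_i\to M$ be smooth, surjective and $\lambda_i$-Lipschitz, with $\lambda_i\to1$ and $\operatorname{vol}(N_i)\to\operatorname{vol}(M)$. By the area formula, for large $i$ some regular value has exactly one preimage. So $\deg f_i=1$ for a suitable orientation, and $\int(\lambda_i^n-\det df_i)\to0$. Hence the bounded functions $\operatorname{dist}(df_i,SO)$ tend to zero in measure, and Theorem 7 applies.

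## 6. Intrinsic flat limits

Assume the hypotheses of Theorem 1. By [SW, Theorem 4.2], all the spaces embed isometrically in one complete separable metric space $Z$, in which the currents $[M_i]$ converge weakly to $T$. In particular $\partial T=0$. Put $\mu_i=\mathrm{vol}_{M_i}$ and $\mu=\|T\|$. Mass is lower semicontinuous on open sets and the total masses converge. Hence $\mu_i\to\mu$ against bounded continuous functions.

We use two facts from Ambrosio–Kirchheim [AK, Theorem 4.5 and Proposition 2.7].

First, up to a null set, $X$ is a countable disjoint union of bi-Lipschitz images of compact subsets of $\mathbb R^n$. In these charts $T$ is integration against a nonzero integer multiplicity. Lipschitz functions thus have differentials almost everywhere. There is a measurable nonzero alternating $n$-form $J$ on covectors such that
$$T(f\,d\pi^1\wedge\dots\wedge d\pi^n)=\int f\,J(d\pi)\,d\mu .$$
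Weak convergence says that $(\det d\pi)\,\mu_i\to J(d\pi)\,\mu$ against bounded Lipschitz functions.

Second, call $x:Z\to\mathbb R^n$ a *frame* if each of its components is $1$-Lipschitz. Then $\mu$ is the least measure that dominates $|J(dx)|\mu$ for every frame $x$. So $|J(dx)|\le1$. Moreover, for each $\varepsilon>0$, almost all of $X$ splits into countably many Borel sets, on each of which some frame has $J(dx)\ge1-\varepsilon$.

We also use the stable form of Hadamard's inequality, which follows by compactness: $n$ Euclidean covectors of length at most $1+o(1)$ and determinant at least $1-o(1)$ are within $o(1)$ of a positive orthonormal basis.

**Lemma 8.** *There is a measurable inner product $g$ on the cotangent spaces of $X$, unique almost everywhere, such that*

1. *$|dh|_g\le\operatorname{Lip}(h)$ almost everywhere, for every Lipschitz function $h$;*
2. *$J=\pm1$ on $g$-orthonormal bases.*

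*On an open set locally isometric to a Riemannian $n$-manifold, $g$ is the given metric.*

**Proof.** Let $\xi^1,\dots,\xi^n,\eta$ be Euclidean covectors of length at most one, and let $c\in\mathbb R^n$ be a unit vector. Write $\xi[a,\eta]$ for the tuple $\xi$ with its $a$-th entry replaced by $\eta$. For each $\delta>0$ there is $C_\delta$ such that
$$\sum_a c_a\det\xi[a,\eta]\le1+\delta+C_\delta(1-\det\xi).$$
This follows by compactness, since the left side is at most $1$ when $\det\xi=1$.

Apply this on $M_i$ with $\xi=dx$ for a frame $x$, and $\eta=dh$ for a $1$-Lipschitz function $h$ on $Z$. Integrate against nonnegative bounded Lipschitz functions and pass to the limit. The same inequality then holds almost everywhere on $X$, with $J$ in place of $\det$.

Choose frames $x^\varepsilon$ piecewise with $J(dx^\varepsilon)\ge1-\varepsilon$, and let $g_\varepsilon$ be the inner product that makes $dx^\varepsilon$ orthonormal. Letting $c$ run through a countable dense set and using Cramer's rule, we get
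$$|dh|_{g_\varepsilon}\le\inf_{\delta>0}\frac{1+\delta+C_\delta\varepsilon}{1-\varepsilon}=1+o(1)\qquad(\varepsilon\to0).$$
Apply this to the components of $x^{\varepsilon'}$. The matrix expressing $dx^{\varepsilon'}$ in terms of $dx^\varepsilon$ has rows of length at most $1+o(1)$ and determinant at least $1-\varepsilon'$. It is therefore almost orthogonal. Thus $g_{1/j}$ converges almost everywhere to an inner product satisfying 1 and 2.

Conversely, $dx^\varepsilon$ is almost orthonormal for any inner product satisfying 1 and 2. This gives uniqueness, also on any Borel subset. A Riemannian metric that locally induces $d$ satisfies 1 and 2, which proves the last statement. ∎

We orient the cotangent spaces by $J$. All the terms in (2) are now defined. The next lemma is a Reshetnyak-type continuity statement; compare Portegies [P].

**Lemma 9.** *Let $h:X\to\mathbb R^l$ be bounded and Lipschitz. There are smooth maps $h_i:M_i\to\mathbb R^l$, with $|h_i|+|dh_i|$ uniformly bounded, such that*
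$$\int_{M_i}\Psi(h_i,dh_i)\,d\mu_i\to\int_X\Psi(h,dh)\,d\mu$$
*for every continuous $\Psi$ on $\mathbb R^l\times\mathbb R^{l\times n}$ that is invariant under the right action of $SO(n)$. Differentials are written in positive orthonormal bases.*

**Proof.** Fix a small $\varepsilon>0$. Constants $C$ will not depend on $\varepsilon$ or $i$. There are finitely many disjoint compact sets $K_j\subset X$ of positive measure, frames $x_j$, and constant matrices $A_j$ such that
$$\mu\Big(X\setminus\bigcup K_j\Big)<\varepsilon,\qquad J(dx_j)\ge1-\varepsilon\text{ a.e. on }K_j,\qquad\operatorname{Lip}\big((h-A_jx_j)|_{K_j}\big)\le\varepsilon .$$
To find them, work in a bi-Lipschitz chart on a set where a frame $x$ has $J(dx)\ge1-\varepsilon$. Outside a set of small measure, $h$ and $x$ agree with $C^1$ maps and $Dx$ is invertible. Near a point $a$, the map $h-Dh(a)Dx(a)^{-1}x$ has arbitrarily small Lipschitz constant. Subdivide and use inner regularity.

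By Lemma 8, on $K_j$ the basis $dx_j$ is almost orthonormal and $|dh-A_jdx_j|\le C\varepsilon$. Hence $|A_j|\le C$.

Extend $h$ to a bounded Lipschitz map on $Z$, and extend $(h-A_jx_j)|_{K_j}$ to a $C\varepsilon$-Lipschitz map $b_j$ on $Z$. The map $A_jx_j+b_j-h$ is $C$-Lipschitz and vanishes on $K_j$. Choose $r\in(0,1)$ so that the $2r$-neighbourhoods of the $K_j$ are disjoint and their open $r$-neighbourhoods $O_j$ have $\mu(\partial O_j)=0$. Let $\eta_j$ be a $1/r$-Lipschitz cutoff function, equal to $1$ on $O_j$ and to $0$ outside the $2r$-neighbourhood. Then
$$h^\varepsilon=h+\sum_j\eta_j\,(A_jx_j+b_j-h)$$
is bounded by $C$ and is $C$-Lipschitz. It equals $h$ on $K_j$, and it equals $A_jx_j+b_j$ on $O_j$.

The nonnegative measures $(1-\det dx_j)\mu_i$ converge weakly to $(1-J(dx_j))\mu$. Therefore
$$\lim_i\Big[\mu_i\Big(Z\setminus\bigcup O_j\Big)+\sum_j\int_{O_j}(1-\det dx_j)\,d\mu_i\Big]\le C\varepsilon .$$
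For large $i$, outside a set of volume $C\sqrt\varepsilon$, each point of $M_i$ thus lies in some $O_j$ and has $\det dx_j\ge1-\sqrt\varepsilon$. At such points $dh^\varepsilon$ is within $o_\varepsilon(1)$ of the orbit $A_j\,SO(n)$. The same is true of $dh$ on $K_j$. Also
$$\int_{O_j}\Psi(h^\varepsilon,A_j)\,d\mu_i\to\int_{O_j}\Psi(h^\varepsilon,A_j)\,d\mu .$$
It follows that
$$\lim_{\varepsilon\to0}\limsup_i\Big|\int\Psi(h^\varepsilon,dh^\varepsilon)\,d\mu_i-\int\Psi(h,dh)\,d\mu\Big|=0 .$$
All arguments of $\Psi$ lie in a fixed compact set, so it suffices to treat countably many $\Psi$. Take a diagonal sequence $\varepsilon_i\to0$, and mollify $h^{\varepsilon_i}|_{M_i}$ at a sufficiently small scale. ∎

**Proof of (2).** Take $m=n+2$, so that $n<q_m<n+1$. Apply Lemma 9 to the map formed by $\Phi$ and all the functions occurring in $\alpha$. We obtain smooth maps $\hat\Phi_i$ and smooth $(n-1)$-forms $\alpha_i$ on $M_i$. Define $Y_i$ by $\iota_{Y_i}\mathrm{vol}=\alpha_i$. Then
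$$e_i:=E(Y_i)-\kappa=|\alpha_i|^2-2*d\alpha_i-\kappa$$
involves only first derivatives of those functions, and is uniformly bounded.

The maps $\hat\Phi_i$ may come close to zero, or vanish, on thin parts of $M_i$. We correct this by the averaged projection of Federer and Fleming [FF]. Choose $c>0$ with $|\Phi|\ge5c$. By Lemma 9, the sets $B_i=\{|\hat\Phi_i|\le4c\}$ have volume tending to zero. Take a smooth function $\rho\ge2c$ on $[0,\infty)$ with $\rho(s)=s$ for $s\ge3c$. For $a\in\mathbb R^{n+1}$ with $|a|<c$, put
$$\Pi_a(z)=a+\rho(|z-a|)\frac{z-a}{|z-a|}.$$
Then $|\Pi_a|\ge c$, the map $\Pi_a$ is the identity on $\{|z|\ge4c\}$, and $|d\Pi_a(z)|\le C/|z-a|$ on $\{|z|\le4c\}$.

Since $q_m<n+1$, the average over $a$ of $\int_{B_i}|\hat\Phi_i-a|^{-q_m}$ is at most $C\operatorname{vol}(B_i)$. The set $\hat\Phi_i(M_i)$ is null in $\mathbb R^{n+1}$. So we can choose $a_i$ outside it such that the smooth map $\Phi_i=\Pi_{a_i}\circ\hat\Phi_i$ satisfies
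$$\int_{B_i}|d\Phi_i|^{q_m}\to0,\qquad\Phi_i=\hat\Phi_i\ \text{ outside }B_i. \tag{16}$$

Write $\Phi_i=(P_i,\chi_i)$. On $\{\chi_i>0\}$, the map $F_{\Phi_i}$ is properly homotopic to $P_i/\chi_i$. The latter is $\Phi_i/|\Phi_i|$ read in a chart of the upper hemisphere. Hence $|\deg F_{\Phi_i}|=|\int_{M_i}\Phi_i^*\omega|$. By (16) and $q_m>n$, the contribution of $B_i$ to this integral tends to zero. Lemma 9, with $\omega$ cut off near the origin, now gives
$$|\deg F_{\Phi_i}|\to|\deg\Phi| .$$

Conditions (1) and (16) are the hypotheses of Proposition 5. Therefore
$$|\deg\Phi|\,|Q|\le\liminf_i\int_{M_i\setminus B_i}G_Q(\hat\Phi_i,d\hat\Phi_i,e_i).$$
Multiply $G_Q$ by a cutoff function of its first argument that vanishes near $0$ and equals $1$ on $\{|z|\ge4c\}$. Lemma 9 then shows that the right side is at most the right side of (2). ∎

**Proof of Theorem 1 and of the last statement of Theorem 3.** We show that (2) implies $R\ge\kappa$ on Riemannian open subsets of $X$. Suppose $R(p)<\kappa$ at a point $p$ of such a subset. By the constancy theorem, near $p$ the current $T$ is $k$ times the fundamental class, for some integer $k$. We have $k\ne0$ because $X$ lies in the support of $T$. By Lemma 8, the canonical metric near $p$ is the given one.

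Take $\Phi,Y,Q$ from Lemma 6, with $\kappa_0=\kappa$ and $m=n+2$. Extend $\Phi$ to $X$ by the constant $(0,-1)$, and extend $\alpha=\iota_Y\mathrm{vol}$ by zero. Writing $\alpha$ in cut-off coordinate functions shows that it has the form required in Theorem 3. The right side of (2) is zero, while the left side is $|k|\,|Q|>0$. This contradiction proves Theorem 1.

The same argument shows that (2) implies $R\ge\kappa$ on a closed manifold. The converse is (2) for a constant sequence. ∎

**Remark.** Inequality (2) also restricts the geometry of singular limits. If $\kappa>0$, every Lipschitz map $(P,\chi):X\to S^n$ of nonzero degree has Lipschitz constant at least $c_n\sqrt\kappa$, with $c_n>0$. Otherwise take $\Phi=(\sqrt\kappa P,\chi)$ and $\alpha=0$. By (12), applied to $(P,\chi)$, we get $2|dF|_1\le\frac12(\kappa+|F|^2)$. The right side of (2) then vanishes for a small ball $Q$ about the origin, which is impossible.

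## References

[AK] L. Ambrosio, B. Kirchheim, *Currents in metric spaces*, Acta Math. 185 (2000).

[Ba] R. Bamler, *A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature*, Math. Res. Lett. 23 (2016).

[BHHSZ] Y. Bi, T. Hao, S. He, Y. Shi, J. Zhu, *A proof for the Riemannian positive mass theorem up to dimension 19*, arXiv:2603.02769.

[BW] S. Brendle, Y. Wang, *A dimension descent scheme for the positive mass theorem in arbitrary dimension*, arXiv:2604.08473.

[BZ] Y. Bi, J. Zhu, *Positive scalar curvature obstructions via singular dimension descent*, arXiv:2606.20528.

[FF] H. Federer, W. Fleming, *Normal and integral currents*, Ann. of Math. 72 (1960).

[G1] M. Gromov, *Dirac and Plateau billiards in domains with corners*, Cent. Eur. J. Math. 12 (2014).

[G2] M. Gromov, *Four lectures on scalar curvature*, arXiv:1908.10612.

[KS] J. Krandel, P. Sweeney Jr., *A smooth intrinsic flat limit with negative curvature*, arXiv:2406.15332.

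[L] M.-C. Lee, *Quantification of scalar curvature under $C^0$ convergence using smoothing*, arXiv:2604.17759.

[LT] M.-C. Lee, P. Topping, *Metric limits of manifolds with positive scalar curvature*, arXiv:2203.01223.

[LUY] M. Lesourd, R. Unger, S.-T. Yau, *The positive mass theorem with arbitrary ends*, J. Differential Geom. 128 (2024).

[Ma] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge, 2012.

[Mo] F. Morgan, *Regularity of isoperimetric hypersurfaces in Riemannian manifolds*, Trans. Amer. Math. Soc. 355 (2003).

[MY1] L. Mazurowski, X. Yao, *Quantification of $C^0$ convergence in dimension three*, arXiv:2604.14087.

[MY2] L. Mazurowski, X. Yao, *Scalar curvature under weak limits of manifolds*, arXiv:2605.03136.

[MY3] L. Mazurowski, X. Yao, *Scalar curvature lower bounds and convergence in measure*, arXiv:2609.34141.

[O] OpenAI, *An integral scalar curvature bound for real simplicial volume*, preprint, October 2026, github.com/openai/math.

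[P] J. Portegies, *Semicontinuity of eigenvalues under intrinsic flat convergence*, Calc. Var. PDE 54 (2015).

[S1] C. Sormani, *Scalar curvature and intrinsic flat convergence*, arXiv:1606.08949.

[S2] C. Sormani et al., *Conjectures on convergence and scalar curvature*, arXiv:2103.10093.

[SW] C. Sormani, S. Wenger, *The intrinsic flat distance between Riemannian manifolds and other integral current spaces*, J. Differential Geom. 87 (2011).

[SY] R. Schoen, S.-T. Yau, *On the structure of manifolds with positive scalar curvature*, Manuscripta Math. 28 (1979).

[Ta] I. Tamanini, *Boundaries of Caccioppoli sets with Hölder-continuous normal vector*, J. Reine Angew. Math. 334 (1982).

[WWXZ] G. Wang, J. Wang, Z. Xie, B. Zhu, *Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds*, arXiv:2609.15907.
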